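\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\pf}{\noindent{\bf PROOF.}\quad}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\begin{center}
\Large{Multiple polylogarithms and all logarithmic periods\\ as Mahler measures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

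\begin{abstract}
For every $n\ge2$ we determine, up to positive rational factors, the set of Mahler measures of integer polynomials in $n$ variables. It consists of all the nonnegative normalized logarithmic periods of weight $n$. In particular, every homogeneous combination of weight $n$ of multiple polylogarithms at algebraic points gives a Mahler measure in $n$ variables, and so does every positive difference of two such measures.
\end{abstract}

\section{Introduction}

Many special numbers have been recognized as Mahler measures. For a nonzero $P\in\C[x_1,\dots,x_n]$, this measure is the average
\[ m(P)=\int_{\T^n}\log|P| \]
over the unit torus $\T^n$, which always carries its Haar measure of mass one.

In one variable and for integer coefficients, $\exp m(P)$ is an algebraic integer. Dixon and Dubickas \cite{DD} studied which ones occur, and Dubickas \cite{Du} showed that their quotients give all positive algebraic numbers. Boyd \cite{B1} asked about the range of $m$ in several variables. The formulae of Smyth \cite{S} and the experiments of Boyd \cite{B2} showed that it contains special values of L-functions, and Deninger \cite{De} explained this by means of regulators.

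Lal\'{\i}n \cite{L1} evaluated measures in up to five variables in terms of multiple polylogarithms, and later treated families in any number of variables \cite{L2}. She observed that in her formulae $\pi^{n-1}m(P)$ is homogeneous of weight $n$, the number of variables.

The opposite problem is to start from a number and find the polynomial. Chinburg asked for this in the case of $\mathrm L'(\chi,1-2k)$, with $\chi$ odd quadratic and $2k$ variables. Guo and Tao realized these values, up to rational factors, by rational functions for all $k$ \cite{GT1}, and by integer polynomials for $k\ge2$ \cite{GT2}. Polynomials are harder to obtain than rational functions, because their measures can be added but there is no evident way to subtract them.

In this paper we solve the opposite problem in general, up to rational factors. We show that in any fixed number $n\ge2$ of variables the subtraction is always possible, and we identify all the numbers that occur. This gives a converse to Lal\'{\i}n's observation.

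\section{Summary of the results}

Semialgebraic sets are always defined over the real algebraic numbers. Put $\omega_n=\frac{\dd x_1}{x_1}\wedge\dots\wedge\frac{\dd x_n}{x_n}$.

\begin{defn}
Let $\cP_n$ be the $\Q$-span of the integrals of $\omega_n$ over compact semialgebraic $n$-chains in $(\C^*)^n$. These are the logarithmic periods of weight $n$. Let
\[ \cV_n=\left\{\re\frac{Z}{(2\pi\ii)^{n-1}} : Z\in\cP_n\right\}. \]
\end{defn}

We have $\cP_k\cP_l\subset\cP_{k+l}$ and $2\pi\ii\in\cP_1$, so $\cV_{n-1}\subset\cV_n$. The space $\cV_1$ is spanned by the logarithms of positive algebraic numbers.

\begin{thm}\label{main}
Let $n\ge2$ and $\alpha\ge0$. The following are equivalent, where $N$ stands for some positive integer.
\begin{enumerate}
\item[(a)] $N\alpha=m(P)$ for some nonzero $P\in\Z[x_1,\dots,x_n]$.
\item[(b)] $N\alpha=m(P)-m(Q)$ for some nonzero $P,Q\in\overline\Q[x_1,\dots,x_n]$.
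\item[(c)] $N\alpha$ is the volume of a compact semialgebraic subset of $\T^{n-1}\times\R_{>0}$, with the measure $\dd r/r$ on the last factor.
\item[(d)] $\alpha\in\cV_n$.
\end{enumerate}
\end{thm}

Give weight $n_1+\dots+n_k$ to the multiple polylogarithm $\Li_{n_1,\dots,n_k}$, and weight one to $\pi\ii$ and to logarithms.

\begin{cor}\label{poly}
Let $Z$ be a homogeneous polynomial of weight $n\ge2$, with rational coefficients, in $\pi\ii$, logarithms of algebraic numbers, and multiple polylogarithms at algebraic points (any value given by a convergent iterated integral). Then there are $N\ge1$ and $P\in\Z[x_1,\dots,x_n]$ with
\[ m(P)=N\left|\re\frac{Z}{(2\pi\ii)^{n-1}}\right|. \]
\end{cor}

For each number in the following table, a positive integer multiple of its absolute value is the measure of an integer polynomial. The entries are justified in Section \ref{examples}.

\begin{center}
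\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|}
\hline
Number & Variables\\
\hline
$\log\frac32$ & 2\\
$D(z)/\pi$, with $D$ the Bloch--Wigner dilogarithm and $z$ algebraic & 2\\
$(\log 2)^3/\pi^2$ & 3\\
$\zeta(n_1,\dots,n_k)/\pi^{n-1}$, of odd weight $n$ & $n$\\
$\mathrm L'(\chi,1-n)$, $\chi$ real primitive, $\chi(-1)=(-1)^{n-1}$ & $n$\\
$\mathrm L'(f,0)$, $f$ a rational newform of weight $n$ and trivial character & $n$\\
\hline
\end{tabular}
\end{center}

The first line shows that Theorem \ref{main} is false for $n=1$. The fifth answers Chinburg's question for all $k\ge1$.

\section{Idea of the proof and some technical steps}

Let $\cK_n$ be the set of numbers satisfying (a). It is closed under sums and under multiplication by nonnegative rationals. It contains $m(P)$ for every nonzero Laurent polynomial over $\Z[\ii]$, as we may multiply $P$ by its conjugate.

\begin{lem}\label{easy}
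If $\Phi$ is a semialgebraic function on $\T^{n-1}$ lying between two positive constants, then $\int\log\Phi\in\cV_n$. For every $n\ge1$, (a) implies (b) and (c), and each of these implies (d).
\end{lem}

\pf
The volume form in (c) is $\pm\omega_n/(2\pi\ii)^{n-1}$. Thus (c) implies (d), and the region under the graph of $\Phi$ gives the first claim. After a substitution $x_j\mapsto x_jx_n^{k_j}$, the leading coefficient of $P$ in $x_n$ is a constant $a$ times a monomial. By Jensen's formula $m(P)=\int\log\Phi$, where $\Phi=|a|\prod\max(1,|y|)$ and $y$ runs over the roots in $x_n$. For integer coefficients $\Phi\ge1$, and $m(P)$ is the volume of $\{1\le r\le\Phi\}$.
\qed

It remains to prove that (d) implies (a). We use positive functionals, a device that Guo and Tao \cite{GT2} applied to a space of cyclotomic integrals.

\begin{lem}\label{HB}
Let $\cV\subset\R$ be a $\Q$-subspace and $\cK\subset\cV\cap\R_{\ge0}$ a convex cone over $\Q$. Suppose that $\cK$ has an order unit, that is, an element $\alpha_0>0$ such that each $\alpha\in\cV$ satisfies $N\alpha_0+\alpha\in\cK$ for some $N$. Suppose also that every $\Q$-linear $\varphi:\cV\to\R$ that is nonnegative on $\cK$ is a multiple of the inclusion. Then $\cK=\cV\cap\R_{\ge0}$.
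\end{lem}

\pf
The function $\rho(\alpha)=\inf\{r\in\Q: r\alpha_0-\alpha\in\cK\}$ is finite and sublinear. Given $\alpha>0$, the Hahn--Banach theorem gives a $\Q$-linear $\varphi\le\rho$ with $\varphi(-\alpha)=\rho(-\alpha)$. It is nonnegative on $\cK$, and $\varphi(\alpha_0)=1$. Hence $\rho(-\alpha)=-\alpha/\alpha_0<0$, and $\alpha\in\cK$.
\qed

The proof goes by induction on $n$, so elements of $\cV_{n-1}$ may be discarded. By Jensen's formula, a Mahler measure is essentially the integral of $\log|y|\,\dd\arg x$ over Deninger's chain $\{|x|=1,\ |y|\ge1\}$. We construct polynomials for which this chain runs $T$ times along a given path, while the measure hardly grows with $T$. Such a polynomial contains a prescribed period with a huge coefficient of either sign. A positive functional must then take almost the right value on that period.

We now fix the notation. A function is \emph{Nash} on a compact set if it is holomorphic near that set and algebraic over the rational functions with coefficients in $\overline\Q$. The \emph{size} of a nonzero polynomial $F$ over $\Z[\ii]$ is $2+\deg F+\log\|F\|_1$. A rational function has size at most $S$ if it is a quotient of two polynomials of size at most $S$. Put
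\[ E(z)=\frac{1+\ii z}{1-\ii z},\quad Y(z)=1+\frac z{z^2+4},\quad s=\frac{1+t}{1-t},\quad \Delta(t)=\min(|s|,|s|^{-1}). \]
On bounded sets $\Delta$ is comparable with $|1-t^2|$.

We write $b$ for a point of $\T^{n-2}$. We write $p=p(b)$ for a product, possibly empty, of distinct factors $(b_j-b_j^{-1})/2\ii$. Thus $p$ is real and $|p|\le1$ on the torus. For an arc $I\subset\T^1$ set
\[ J(w;I)=\int_{I\times\T^{n-2}}\sgn p(b)\,\log|w(x,b)|. \]
Here $w$ and $(w-1)/p$ are Nash on $\T^{n-1}$, and $w$ has no zeros. We omit $I$ when it is the upper half circle. By taking roots we may always assume that $w$ is as close to $1$ as we like.

\begin{prop}\label{normal}
The space $\cV_n$ is spanned by the numbers $J(w)$. Moreover, for each $\nu\in\cV_{n-1}$ there is an identity
\[ \frac{\arg E(\delta)}{2\pi}\,\nu=\sum_j r_jJ(w_j(\cdot,\delta)),\qquad |\delta|\le\tfrac12, \]
with $r_j\in\Q$ and with $w_j$ as above and Nash also in $\delta$.
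\end{prop}

This is proved in Appendix 1. The next statement, proved in Appendix 2, provides the chains that run $T$ times from $-1$ to $1$.

\begin{prop}\label{model}
There are absolute constants $R,C_0\in\Z_{\ge2}$ and $0<\kappa<1$ such that, for every $T\ge1$, there are $z,c\in\Q(\ii)(t)$ of size at most $C_0T^{C_0}$ with the following property. Let $p$ be real with $0<|p|\le1$, and let $k=\pm1$. Let $f$ be holomorphic on $|t|\le2R$ with $|f|\le\kappa|p|\Delta^T$. Let $g$ be holomorphic on $|t|\le R$ with $|\re g|\le\kappa\Delta^T$. Put $x=E(pz)\exp f$ and $y=Y(z)^kc\exp g$. Then:
\begin{enumerate}
\item[(i)] $|x|\ne1$ for $R\le|t|\le2R$;
\item[(ii)] $1/40\le|Y(z)^kc|\le3$ wherever $|t|\ge R$ or $|x|=1$;
\item[(iii)] the chain $\{|t|\le R,\ |x|=1,\ |y|\ge1\}$, oriented by $\arg x$, has boundary $kT\sgn(p)([1]-[-1])$.
\end{enumerate}
\end{prop}

Our functions will depend on parameters $\xi$ in a compact real box $\Xi$. We evaluate them at rational parameters. We let $L$ be $2$ plus the largest logarithmic height of the rational parameters in use. Constants $C$ may depend on the family, but not on the values of the parameters, nor on $T$.

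Let $D_1=\{|t|\le R\}$ and $D_2=\{|t|\ge2R\}\cup\{\infty\}$. These are disjoint discs in the coordinate $\tau=1/(t-3R/2)$. Put $\Omega_j=D_j\times\T^{n-2}\times\Xi$ and $A=\Q(\ii)[\tau,b^{\pm1},\xi]$. We need an analogue of a Pisot number. Isolating one conjugate in Jensen's formula is a familiar idea; compare \cite{Du,GT1}.

\begin{lem}\label{pisot}
Let $v$ be Nash on $\Omega_1$ and let $\eta>0$ be small. There is a Nash function $e$ on $\Omega_1$ with $|e-1|<\eta$, such that $e$ and $ev$ are integral over $A$ and $v\in\mathrm{Frac}(A)(e)$. Moreover, all the other roots of the minimal polynomial of $e$ over $\Omega_1$, and all its roots over $\Omega_2$, have modulus less than $\eta$.
\end{lem}

\pf
Let $\mathcal X$ be the normalization of $\mathrm{Spec}\,A$ in $\mathrm{Frac}(A)(v)$. The given branch defines a section over a neighborhood of $\Omega_1$. Since $\mathcal X(\C)$ is normal, this section is open and closed in the preimage of that neighborhood. The ideal $\{g\in\mathcal O(\mathcal X): gv\in\mathcal O(\mathcal X)\}$ has no zero on the section. Let $g_j$ generate it as an $A$-module.

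By Cartan's Theorem B, the function equal to $1$ on the section and to $0$ elsewhere is $\sum f_jg_j$, with $f_j$ holomorphic near $\Omega_1\cup\Omega_2$. By Runge's theorem we approximate the $f_j$ by elements of $A$, and obtain $e$. It generates the field, because it separates one point of a fiber from all the others.
\qed

For nonvanishing $f,g$, with $f$ close to $1$ and $f=1$ at $t=\pm1$, define
\[ \langle f,g\rangle=\int_{\T^{n-2}}\sgn p\cdot\re\frac1{2\pi\ii}\int_{-1}^1\log f\,\dd\log g
=\int_{\T^{n-2}}\frac{\sgn p}{2\pi}\int_{-1}^1\vartheta(f,g). \]
The inner integrals are taken in $t$, and $\vartheta(f,g)=\log|f|\,\dd\arg g-\log|g|\,\dd\arg f$. Recall that for $f,g$ meromorphic on a disc or on the sphere, $\vartheta(f,g)$ is closed away from their zeros and poles. Its integral over a closed cycle is $2\pi$ times an integer combination of the logarithms of the moduli of the tame symbols.

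If one entry of $\langle f,g\rangle$ is close to $1$, we can make both close to $1$.

\begin{lem}\label{both}
Let $h$ and $g$ be Nash on $\{|t|\le2R\}\times\T^{n-2}\times\Xi$, with $g$ nonvanishing. Put $r_1=1-t^2$, $r_2=t-t^3$ and $u_j=1+\varepsilon pr_j(t)$. There are Nash functions $v_j$ on $\Omega_1\times[0,\varepsilon_0]$ with $|v_j-1|\le C\varepsilon\Delta$ and
\[ \langle1+\varepsilon^2p(1-t^2)h,\,g\rangle=\langle v_1,u_1\rangle+\langle v_2,u_2\rangle. \]
Here $\varepsilon_0$ and $C$ depend only on bounds for $|h|$, $|g|$ and $1/|g|$.
\end{lem}

\pf
The derivatives $r_1'$ and $r_2'$ are coprime. A B\'ezout identity for their squares factors the first entry as $f_1f_2$, with $f_j=1+\varepsilon^2p(1-t^2)r_j'^2h_j$. Drop the index $j$. The equation $u(t+r'(t)q)=u(t)f(t)$ reduces to
\[ q+O(q^2)=\varepsilon(1-t^2)hu, \]
where the left side is a polynomial in $t$ and $q$. It has a small Nash solution, divisible by $\varepsilon(1-t^2)$. The map $\phi(t)=t+r'(t)q$ is close to the identity and fixes $\pm1$. Put $v=g/(g\circ\phi^{-1})$. A change of variable and an integration by parts give
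\[ \int_{-1}^1(\log u\circ\phi-\log u)\,\dd\log g=-\int_{-1}^1\log u\,\dd\log v=\int_{-1}^1\log v\,\dd\log u. \]
\qed

Finally, we will use the polynomials
\[ F_{M,T}(X)=X^M\sum_{j<T}\binom{M-1+j}{j}(1-X)^j. \]
The derivative of $F_{M,T}$ is $T\binom{M+T-1}{T}X^{M-1}(1-X)^{T-1}$. It follows that $F_{T,T}(1-X)=1-F_{T,T}(X)$ and that
\begin{equation}\label{Fbound}
\begin{aligned}
|F_{M,T}(X)-1|&\le3(M|X-1|)^T&&\text{if }M|X-1|\le1,\\
|F_{T,T}(X)-1|&\le(8|X-1|)^T&&\text{if }|X-1|\le1.
\end{aligned}
\end{equation}

\section{Periods of weight one}

The induction starts with the following case. In this section $s$ and $t$ are independent variables.

\begin{thm}\label{logs}
Every nonnegative element of $\cV_1$ lies in $\cK_2$.
\end{thm}

\pf
The logarithms of Pisot numbers span $\cV_1$. Indeed, a positive algebraic integer becomes a Pisot number after multiplication by a high power of a Pisot generator of its field.

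Fix $T\ge3$. By Runge's theorem choose $f\in\Q(\ii)(s)$ such that, on the circles $|s|=j$ with $1\le j\le2T+1$, we have $|f|>2$ for odd $j$ and $|f|<1/2$ for even $j$. We may assume that $f(0)\ne0,\infty$ and $|f(\infty)|\ne1$. Let $M=\deg f$ and
\[ x=f(s)\left(\frac s{s-\varepsilon}\right)^M, \]
with $\varepsilon>0$ a small rational. The curve $Z=\{|x|=1\}$ carries the measure $\mu=\dd\arg x/2\pi$, of mass at most $2M$. Let $\Gamma$ be the part of $Z$ in the annuli $j<|s|<j+1$, $1\le j\le2T$, with $j$ of a chosen parity. The winding number of $\Gamma$ about $0$ is $\pm T$, according to the parity.

Choose $g\in\Q(\ii)(s)$ without poles on $Z$, with $|g|>2$ on $\Gamma$ and $|g|<1/2$ on the rest of $Z$. Choose $r\in\Q(\ii)[s]$ with $r(0)=1$ that vanishes at all the other finite zeros and poles of $x$. Put
\[ y_t=t\,g(s)\bigl(1+(t-1)r(s)\bigr). \]
Clear denominators in $X_1-x$ and $X_2-y_t$, and take the resultant in $s$. We obtain $G_t\in\Z[\ii][t,X_1,X_2]$, of degree at most $4M$ in $t$. By Jensen's formula,
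\[ m(G_t)=m(G_0)+\int_Z\log^+|y_t|\,\mu. \]
Put $a_0=m(G_0)$ and $a_1=m(G_1)$. Both lie in $\cK_2\cap\cV_1$, since $\Gamma$ is closed. For $t$ near $0$ we have $m(G_t)=a_0$. For real $t$ near $1$, the residue theorem gives
\[ m(G_t)=a_1+(\mu(\Gamma)\pm TM)\log t. \]

Let $\theta$ be a Pisot number of degree $D$. Choose $l,k\to\infty$ with $t=\theta^l/2^k\to1$. The other conjugates of $t$ tend to $0$. Multiplying the corresponding polynomials and clearing the power of $2$, we find
\begin{equation}\label{loggadget}
a_1+(D-1)a_0+4MDk\log2+(\mu(\Gamma)\pm TM)(l\log\theta-k\log2)\in\cK_2.
\end{equation}

Take first $T=3$. Then (\ref{loggadget}) shows that $\log2$, plus the constants $a_0,a_1$ for both signs, is an order unit for the cone $\cK_2\cap\cV_1$ in $\cV_1$. Let $\varphi$ be nonnegative on this cone, and put $c_\varphi=\varphi(\log2)/\log2$. Apply $\varphi$ to (\ref{loggadget}) for any $T$, divide by $l$, and pass to the limit. The two signs give
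\[ |\varphi(\log\theta)-c_\varphi\log\theta|\le\frac{4Dc_\varphi\log\theta}{T-2}. \]
Let $T\to\infty$ and apply Lemma \ref{HB}.
\qed

\section{Construction of the polynomials}

This section contains the main step. Define the constant
\[ \mu_p=\int_{\T^{n-2}}\frac1{\pi}\int_0^\infty\log Y(z)\,\frac{|p|\,\dd z}{1+p^2z^2}. \]

\begin{thm}\label{key}
Let $v$ be Nash on $\Omega_1$, and let $u=1+\varepsilon pr_j(t)$ with $j=1$ or $2$. Fix rational values of $\xi$ and $\varepsilon$. Let $T\ge1$ and $F_1,F_2\in\Z[X]$, and suppose that $U=F_1(u)$ and $V=F_2(v)$ satisfy, for all $b\in\T^{n-2}$,
\begin{equation}\label{flat}
|U-1|\le\tfrac\kappa4|p|\Delta^T\quad(|t|\le2R),\qquad |V-1|\le\tfrac\kappa4\Delta^T\quad(|t|\le R).
\end{equation}
Put $S_i=\mathrm{size}(F_i)+T^{C_0}$. Then for each sign there is $\alpha\in\cK_n$ with
\[ \alpha\equiv T\bigl(\mu_p\pm\langle V,U\rangle\bigr)\pmod{\cV_{n-1}},\qquad \alpha\le CL\,S_1S_2\log S_2. \]
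The constant $C$ depends only on the family $v$.
\end{thm}

In particular, $\mu_p$ and $\langle V,U\rangle$ lie in $\cV_n$.

\medskip
\pf
\emph{Step 1: removing the other branches.} Take $e$ from Lemma \ref{pisot}, with $\eta$ a small absolute constant. Let $e_\pm(b)$ be its values at $t=\pm1$. Let $e_\pm^*$ be the Nash functions equal to $\overline{e_\pm}$ on the torus. These five functions generate a field $\mathbb F$ of bounded degree over $\Q(\ii)(\tau,b)$. It contains $v$: if $\Pi$ is the minimal polynomial of $e$ over $A$, then $\Pi'(e)ev\in A[e]$, and $\Pi'(e)$ has no zero on $\Omega_1$.

Over a generic point $(t,b)$ with $t\in D_1\cup D_2$, consider the embeddings $\iota$ of $\mathbb F$ into germs of functions. Over $D_1$ one of them is the given one, which we call the main branch. On every other branch, the five functions have modulus at most $2$, and at least one has modulus less than $\eta$.

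Let $\ell$ be linear in $\tau$ with $\ell=1/e_\pm$ at $t=\pm1$. Let $H=\lceil C_1S_2\rceil$, with $C_1$ large, and let $N=\lceil\log H\rceil\ge2$. Define
\[ \beta=e_+e_-e_+^*e_-^*,\qquad \Theta=F_{H,T}\circ F_{N,N},\qquad \sigma=(2\beta)^{5NH}\,\Theta(e\ell)\,V. \]
Let $a$ be a root of $a+a^{-1}=1/\sigma$. In the rest of this step, the constants $C$ do not depend on $\eta$.

On the main branch, $\beta$ is real and close to $1$, and $|e\ell-1|\le C\eta\Delta$. By (\ref{Fbound}) we get $|F_{N,N}(e\ell)-1|\le C\eta\Delta/H$, and then $|\Theta(e\ell)-1|\le3(C\eta\Delta)^T$. So $\sigma$ is a large real number, independent of $t$, times a function within $\kappa\Delta^T/2$ of $1$. Hence $a$ is holomorphic on $D_1$, and
\begin{equation}\label{amain}
\bigl|\log|a|\bigr|\le\tfrac\kappa4\Delta^T.
\end{equation}

The polynomial $\Theta$ is divisible by $X^{NH}$, has degree at most $4NH$, and satisfies $\|\Theta\|_1\le C^{NH}$. On any other branch we have $|\beta e\ell|\le C|e|$ and $|\beta e|\le C\min(\eta,|e|)$. Therefore
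\[ |\sigma/V|\le(C|\beta e|)^{NH}\le(|e|/4)^H. \]
Since $ev$ is integral, it is bounded on all branches. Thus $\max(1,|V|)\le(C'/|e|)^{S_2}$, with $C'$ depending on the family. For $C_1$ large we conclude that, off the main branch,
\begin{equation}\label{aother}
|\sigma|\max(|V|,|V|^{-1})\le10^{-3}.
\end{equation}

\emph{Step 2: the polynomials.} Take $z$ and $c$ from Proposition \ref{model}. Fix the sign in the statement. For $j,k\in\{1,-1\}$ put
\[ x=E(pz)\,U^j,\qquad y=\bigl(Y(z)\,V^{\pm j}\bigr)^kc. \]
Let $B(\tau,b,X_1)$ be the numerator of $X_1-x$ in lowest terms over $\Z[\ii]$. Let $Q(\tau,b,X_2)$ be obtained by clearing denominators in
\[ \prod_\iota\bigl(X_2^2-\iota(y/\sigma)X_2+\iota(y)^2\bigr), \]
whose roots are the branches of $ya^{\pm1}$. Set $P_{j,k}=\mathrm{Res}_\tau(B,Q)$. This is a Laurent polynomial over $\Z[\ii]$ in the $n$ variables $b,X_1,X_2$. It is nonzero, because the roots of $B$ in $\tau$ are transcendental over $\Q(\ii)(b,X_2)$.

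We have $\deg_\tau B\le CS_1$ and $m(B)\le CLS_1$. The functions $y$ and $\sigma$ are quotients of polynomials of size at most $CS_2\log S_2$ in $\tau,e,ev,e_\pm,e_\pm^*$. The last six become integral over $\Z[\ii][\tau,b^{\pm1}]$ after multiplication by an integer at most $\exp(CL)$. All their conjugates are bounded by $C(1+|\tau|)^C$ for $b$ on the torus. So we may take $Q$ with $\deg_\tau Q\le CS_2\log S_2$ and $m(Q)\le CLS_2\log S_2$. The expression of the resultant in terms of roots now gives
\begin{equation}\label{cost}
\begin{aligned}
m(P_{j,k})&\le m(Q)\deg_\tau B+m(B)\deg_\tau Q+\deg_\tau B\,\deg_\tau Q\,\log2\\
&\le CL\,S_1S_2\log S_2.
\end{aligned}
\end{equation}

\emph{Step 3: their measures.} Let $Z_b=\{t:|x(t,b)|=1\}$, for $p(b)\ne0$. By Proposition \ref{model}(i), this curve lies in the interior of $D_1\cup D_2$. The leading coefficient of $P_{j,k}$ in $X_2$ involves only $n-1$ variables. By Lemma \ref{easy} and Jensen's formula,
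\[ m(P_{j,k})\equiv\int_{\T^{n-2}}\frac1{2\pi}\int_{Z_b}\sum_\iota\bigl(\log^+|ya|+\log^+|y/a|\bigr)\,\dd\arg x\pmod{\cV_{n-1}}, \]
where each summand is evaluated on the branch $\iota$.

Off the main branch, (\ref{aother}) and Proposition \ref{model}(ii) show that exactly one of $|ya^{\pm1}|$ exceeds $1$. The summand is then
\[ \log|y/\sigma|+\log\left|\frac{1+\sqrt{1-4\sigma^2}}2\right|. \]
The terms $\log|y/\sigma|$, summed over \emph{all} branches, contribute the measure of a rational function of $(b,X_1)$. This lies in $\cV_{n-1}$, and we subtract it. Let $G$ be the product of $(1+\sqrt{1-4\sigma^2})/2$ over the branches other than the main one. For generic $b$ it is single valued, and bounded above and below, outside a finite subset of $D_1\cup D_2$. So it is holomorphic and nonvanishing on both discs. What remains of the inner integral is
\begin{equation}\label{inner}
\sum_{i=\pm1}\int_{\Gamma_i}\vartheta(ya^i,x)-\int_{Z_b\cap D_1}\vartheta(y/\sigma,x)+\int_{Z_b}\vartheta(G,x).
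\end{equation}
Here $y,a,\sigma$ are on the main branch, and $\Gamma_i=\{t\in Z_b\cap D_1:|ya^i|\ge1\}$. This expression is bounded in $b$.

The last two integrals in (\ref{inner}) are over closed cycles in discs. Let $\gamma$ be a path from $-1$ to $1$ in $D_1$ that avoids the zeros and poles of $E(pz)$, $Y(z)$ and $c$, chosen semialgebraically in $b$. By (\ref{flat}), (\ref{amain}) and Proposition \ref{model}(iii), each $\Gamma_i-kT\sgn(p)\gamma$ is a closed cycle. Up to integrals over closed cycles, (\ref{inner}) therefore equals
\[ 2kT\sgn p\int_\gamma\vartheta(y,x), \]
since the terms with $a$ cancel. The mixed terms cancel when we add the four polynomials:
\[ \sum_{j,k}k\,\vartheta(y,x)=4\,\vartheta\bigl(Y(z),E(pz)\bigr)\pm4\,\vartheta(V,U). \]
The path $z(\gamma)$ goes from $0$ to $\infty$, so it differs from the positive real axis by a closed cycle. Thus
\[ \sum_{j,k}m(P_{j,k})\equiv8T\bigl(\mu_p\pm\langle V,U\rangle\bigr)+\int_{\T^{n-2}}\rho(b)\pmod{\cV_{n-1}}, \]
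where $\rho(b)$ collects the closed cycles.

The function $\rho$ is an integer combination of logarithms of moduli of tame symbols, and these symbols are algebraic functions of $b$. By Hardt's triviality theorem \cite{BCR}, the integers are constant on the pieces of a finite semialgebraic partition. Also $\rho$ is bounded, being a difference of bounded functions. Lemma \ref{easy} gives $\int\rho\in\cV_{n-1}$. Take $\alpha=\frac18\sum m(P_{j,k})$ and use (\ref{cost}).
\qed

\section{Periods of higher weight}

Let $n\ge2$. By Theorem \ref{logs} and induction, we may assume that
\begin{equation}\label{ind}
\cV_{n-1}\cap\R_{\ge0}\subset\cK_n.
\end{equation}

Consider a short arc $I$ of angle $\theta$, parametrized by $x(t)=x_0E(\delta t)$ for $-1\le t\le1$. Put
\[ W=\frac{w(x(t),b)\,w(x(-t),b)}{w(x(1),b)\,w(x(-1),b)}. \]
For small $\delta$ this is holomorphic on $|t|\le2R$. It equals $1$ where $p=0$, $t=\pm1$ or $\delta=0$, and it is even in $\delta$. Hence
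\begin{equation}\label{arc}
W=1+\delta^2p(1-t^2)h,\qquad 2J(w;I)=\langle W,E(\delta t)\rangle+\frac\theta{2\pi}\,\nu.
\end{equation}
Here $h$ is Nash in $t,b,x_0,\delta$. The number $\nu$ is the integral over $\T^{n-2}$ of $\sgn p\cdot\log|w(x(1),b)\,w(x(-1),b)|$, which lies in $\cV_{n-1}$ by Lemma \ref{easy}.

\begin{lem}\label{unit}
The cone $\cK_n$ has an order unit in $\cV_n$.
\end{lem}

\pf
Theorem \ref{key} with $T=1$ and $F_1=F_2=1$ gives $\alpha_p\in\cK_n$ congruent to $\mu_p$. Let $\alpha_0=\log2+\sum_p\alpha_p$. Call $\alpha$ dominated if $N\alpha_0\pm\alpha\in\cK_n$ for some $N$. The dominated numbers form a $\Q$-subspace, which contains $\cV_{n-1}$ by (\ref{ind}).

Cut the half circle into equal short arcs, so that $\theta/2\pi$ is rational. By Proposition \ref{normal} and (\ref{arc}), it suffices to treat $\langle W,E(\delta t)\rangle$. Replace $W$ by $W^{\varepsilon^2}=1+\varepsilon^2p(1-t^2)h_\varepsilon$, with $\varepsilon$ a small rational. The functions $h_\varepsilon$ are uniformly bounded, so Lemma \ref{both} applies. Each $\langle v_j,u_j\rangle$ is dominated, by Theorem \ref{key} with $T=1$ and $F_1=F_2=X$.
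\qed

Now let $\varphi:\cV_n\to\R$ be $\Q$-linear and nonnegative on $\cK_n$. Put
\[ c_\varphi=\varphi(\log2)/\log2,\qquad \psi(\alpha)=\varphi(\alpha)-c_\varphi\alpha. \]
By (\ref{ind}), $\varphi$ is monotone on $\cV_{n-1}$. Comparing with rational multiples of $\log2$, we see that $\psi$ vanishes there. We must show that $\psi=0$.

Since $\psi(\alpha)\ge-c_\varphi\alpha$ on $\cK_n$, the two signs in Theorem \ref{key} give
\begin{equation}\label{psikey}
|\psi\langle V,U\rangle|\le C+\frac{CL\,S_1S_2\log S_2}T.
\end{equation}
From here on, constants may also depend on $\varphi$.

\begin{prop}\label{lip}
Let $h$ and $g$ be as in Lemma \ref{both}. For rational $\xi\in\Xi$ and small rational $\lambda$,
\[ |\psi\langle1+\lambda p(1-t^2)h,\,g\rangle|\le C|\lambda|L^C. \]
\end{prop}

\pf
We may assume that $\lambda=\varepsilon^2$ with $\varepsilon>0$ rational. Indeed, we can write $\lambda=\varepsilon^2\xi'$ with $\varepsilon$ a power of $2$ and $\frac14\le|\xi'|\le1$, and absorb $\xi'$ into $h$ as a new parameter. Call the value of $\psi$ in the statement $\Phi(\varepsilon)$.

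We first prove a weaker bound. Let $(v,u)$ be one of the pairs of Lemma \ref{both}. Take
\[ M=\lfloor\varepsilon^{-1/2}\rfloor,\qquad T=\lfloor M^{1/C_0}\rfloor,\qquad F=F_{M,T},\qquad G=F/X^M. \]
The sizes of $F$ and $G$ are at most $CM$ and $CT\log M$. By (\ref{Fbound}), for small $\varepsilon$ the functions $F(u)$ and $F(v)$ satisfy (\ref{flat}). The functions $u,v,G(u),G(v)$ satisfy it with exponent $1$ in place of $T$. We have
\[ M^2\langle v,u\rangle=\langle F(v),F(u)\rangle-M\langle G(v),u\rangle-M\langle v,G(u)\rangle-\langle G(v),G(u)\rangle. \]
Apply (\ref{psikey}) to each term on the right. We obtain
\[ M^2|\psi\langle v,u\rangle|\le CL^4\left(\frac{M^2}T+MT+T^2\right). \]
Since $T^2\le M$, this gives
\begin{equation}\label{holder}
|\Phi(\varepsilon)|\le C\varepsilon^{1/(2C_0)}L^4.
\end{equation}

The exponent in (\ref{holder}) is the same for all families. This lets us improve it by the argument used for Marchaud's inequality in approximation theory. Let $S$ be the substitution $\varepsilon\mapsto2\varepsilon$, and let $k=4C_0$. The operator $\prod_{i=1}^k(S-4^i)$ kills $\varepsilon^2,\dots,\varepsilon^{2k}$. It therefore sends $\log(1+\varepsilon^2p(1-t^2)h)$ to $\log(1+\varepsilon^{2k+2}p(1-t^2)h')$, where $h'$ is a Nash family with the additional parameter $\varepsilon$. By (\ref{holder}) for this family,
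\[ \Bigl|\prod_{i=1}^k(S-4^i)\,\Phi(\varepsilon)\Bigr|\le C\varepsilon^2L^4. \]

Suppose that $|\Psi(\varepsilon)|\le CL^C$ and $|\Psi(2\varepsilon)-4^i\Psi(\varepsilon)|\le C\varepsilon^2L^C$ for small $\varepsilon$, with $i\ge1$. Doubling $\varepsilon$ until it reaches a fixed size takes $O(L)$ steps. Each step contributes at most $C\varepsilon^2L^C$ to $|\Psi(\varepsilon)|$, and so does the final value. Hence $|\Psi(\varepsilon)|\le C\varepsilon^2L^{C+1}$. In this way we remove the $k$ factors one at a time.
\qed

Next we treat the last term of (\ref{arc}).

\begin{lem}\label{prism}
If $\nu\in\cV_{n-1}$, and $\theta$ is real with $\exp(\ii\theta)\in\Q(\ii)$, then $\psi(\theta\nu/2\pi)=0$.
\end{lem}

\pf
The function $\Lambda(\theta)=\psi(\theta\nu/2\pi)$ is additive, and $\Lambda(2\pi)=0$. For small $\theta$ write $\exp(\ii\theta)=E(\delta)$ with $\delta\in\Q$. The identity in Proposition \ref{normal} vanishes at $\delta=0$, so we may replace $w_j$ by $w_j(\cdot,\delta)/w_j(\cdot,0)$. Then $w_j-1$ is divisible by $\delta p$.

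Cut the half circle into a fixed number of equal short arcs, and apply (\ref{arc}) to each. The resulting functions $W-1$ are divisible by $\delta p(1-t^2)$. By Proposition \ref{lip},
\[ |\Lambda(\theta)|\le C|\theta|\,\bigl(2+\mathrm{ht}(\exp\ii\theta)\bigr)^{C}, \]
where $\mathrm{ht}$ is the logarithmic Weil height.

Now let $\theta$ be arbitrary, fix $K>C+1$, and let $N\to\infty$. Choose an integer $k$ with $|\theta-2\pi k/N|\le\pi/N$. Choose $\theta'$ with $|\theta'-2\pi k/N|\le N^{-K}$, such that $\exp(\ii\theta')$ lies in $\Q(\ii)$ and has height $O(\log N)$. Then
\[ \Lambda(\theta)=\Lambda(\theta-\theta')+\frac{\Lambda(N\theta'-2\pi k)}N
=O\!\left(\frac{(\log N)^C}N+\frac{(N\log N)^C}{N^{K}}\right), \]
which tends to $0$.
\qed

\noindent{\bf PROOF OF THEOREM \ref{main}.}\quad
Cut the upper half circle at the points $E(j/N)^2$, for $0\le j\le N$. The arc that starts at $E(\xi)^2$ has $x_0=E(\xi)^2E(\delta)$, with $\delta\le1/N$ rational of height $O(\log N)$. So all these arcs belong to a single Nash family with parameters $(\xi,\delta)$. By (\ref{arc}), Proposition \ref{lip} and Lemma \ref{prism},
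\[ |\psi(J(w))|\le N\cdot CN^{-2}(\log N)^C. \]
Letting $N\to\infty$ gives $\psi(J(w))=0$, so $\psi=0$ by Proposition \ref{normal}. Lemmas \ref{HB} and \ref{unit} now give $\cK_n=\cV_n\cap\R_{\ge0}$. This completes the induction, and Lemma \ref{easy} supplies the other implications.
\qed

\section{Examples: polylogarithms and L-values}\label{examples}

\noindent{\bf PROOF OF COROLLARY \ref{poly}.}\quad
Up to sign, a multiple polylogarithm of weight $k$ is an iterated integral
\[ \int_{a_0}^{a_{k+1}}\frac{\dd t}{t-a_1}\circ\dots\circ\frac{\dd t}{t-a_k},\qquad a_1\ne a_0,\quad a_k\ne a_{k+1}, \]
along a path whose interior avoids $a_1,\dots,a_k$ (see \cite{L1}). It suffices to show that it lies in $\cP_k$ when the $a_j$ are algebraic. By the formulae for composition and reversal of paths, we need only consider two kinds of segments. Those that avoid the $a_j$ clearly give elements of $\cP_k$. The others may be taken to be $[0,\varepsilon]$, with $a_1\ne0$ and $\varepsilon$ small.

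In the second case we integrate $\dd\log f\wedge\bigwedge_{j\ge2}\dd\log(t_j-a_j)$ over $0<t_1<\dots<t_k<\varepsilon$, where $f=1-t_1/a_1$. We run through the indices with $a_j=0$ in increasing order. At each stage $|f-1|\le Ct_j$ for a rational $C$. Put $q=10Ct_j$ and $f'=f(1+q)$. Then
\[ \dd\log f\wedge\dd\log t_j=\dd\log f'\wedge\dd\log\frac q{f'-1}. \]
For small $\varepsilon$, the quotient $(f'-1)/q$ is within $1/5$ of $1$. So we may replace $(f,t_j)$ by $(f',q/(f'-1))$ and continue. At the end, the simplex is mapped semialgebraically into a compact subset of $(\C^*)^k$.
\qed

This gives the first four lines of the table; for the second, take $Z=\Li_2(z)+\log|z|\log(1-z)$. For the fifth, let $F$ be the conductor of $\chi$ and take $Z=\sum_{a\bmod F}\chi(a)\Li_n(\exp(2\pi\ii a/F))$. By the evaluation of the quadratic Gauss sum and the functional equation, $Z/(2\pi\ii)^{n-1}$ is a nonzero rational multiple of $\mathrm L'(\chi,1-n)$.

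\begin{cor}\label{reg}
Let $f_1,\dots,f_n$, with $n\ge2$, be units on a smooth variety $X$ of dimension $n-1$ over $\overline\Q$. Let $\gamma\in H_{n-1}(X(\C),\Q)$. Let $(2\pi\ii)^{n-1}\alpha$ be the integral over $\gamma$ of the Beilinson regulator of $\{f_1,\dots,f_n\}$. Then $|\alpha|\in\cK_n$.
\end{cor}

\pf
The regulator divided by $(2\pi\ii)^{n-1}$ is the pullback of a real form on $(\C^*)^n$. This form vanishes on $\T^n$ and has differential $\pm\re(\omega_n/(2\pi\ii)^{n-1})$ \cite{De}. Represent $\gamma$ by a semialgebraic cycle, and retract its image radially onto $\T^n$. Stokes' theorem gives $\alpha\in\cV_n$.
\qed

The last line of the table uses the theorem of Beilinson, Deninger--Scholl and Gealy \cite{DS,Ge}. Let $f$ be as in the table, and let $\overline X$ be a smooth projective Kuga--Sato variety of dimension $n-1$ and suitable level. The theorem gives a class in $H^n_{\mathcal M}(\overline X,\Q(n))$ and a rational homology class $\gamma$ in the $f$-isotypic part, for which the regulator integral is a nonzero rational multiple of $(2\pi\ii)^{n-1}\mathrm L'(f,0)$.

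By the Nesterenko--Suslin--Totaro theorem, this class is a combination of symbols on a dense open set $X$. The kernel of $H^{n-1}(\overline X)\to H^{n-1}(X)$ has no part of Hodge type $(n-1,0)$ or $(0,n-1)$, so it is orthogonal to $\gamma$. Hence $\gamma$ comes from $X$, and Corollary \ref{reg} and Theorem \ref{main} apply.

\section{Concluding remarks}

The agreement between weight and number of variables found in \cite{L1} reflects a general fact. Up to a rational factor, the only conditions on a Mahler measure in $n\ge2$ variables are that it be a normalized logarithmic period of weight $n$ and that it be nonnegative.

Our proof passes through the Hahn--Banach theorem, and gives no bound for $N$ or for the degree of $P$. It therefore says nothing about Lehmer's problem. Nor does it decide identities for a polynomial given in advance, such as those conjectured in \cite{B2}.

\section*{Appendix 1: Proof of Proposition \ref{normal}}

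Each $J(w)$ lies in $\cV_n$ by Lemma \ref{easy}. For the converse put $d=n-1$. Call a holomorphic function $F$ \emph{logarithmic} if $\exp F$ is Nash. Such functions form a $\Q$-vector space. By multilinearity we may divide them by large integers whenever we need them to be small.

\medskip
\emph{Step 1: Nash cubes.} The boundary of a semialgebraic $n$-chain lies in a hypersurface $X$ defined over $\overline\Q$. The integral of $\omega_n$ depends only on the class of the chain in $H_n((\C^*)^n,X)$ \cite{HM}. By embedded resolution, this group equals $H_n(\widetilde X,D)$, where $\widetilde X$ is smooth and $D$ has simple normal crossings.

On a smooth variety over $\overline\Q$, Nash simplices compute singular homology. The usual proof for smooth simplices applies, because barycentric subdivision and linear homotopies in an \'etale chart preserve Nash simplices. Apply this to $\widetilde X$ and to all intersections of components of $D$. By the Mayer--Vietoris double complex, our class is represented by Nash simplices.

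A simplex is a polynomial image of a cube. By Stokes' theorem, $\cP_n$ is therefore spanned by the integrals of
\begin{equation}\label{form}
F_0\,\dd F_1\wedge\dots\wedge\dd F_d
\end{equation}
over $\partial[0,1]^n$, where the $F_j$ are logarithmic on $[0,1]^n$ and $F_j(0)=0$.

\medskip
\emph{Step 2: some function vanishes on each face.} Choose a map $[0,1]^d\to\partial[0,1]^n$ of degree one that sends the boundary to $0$ and is polynomial over $\Q$ on each cell of a rational grid. To obtain it, start from a continuous map and a fine grid. Round its values at the vertices to rational points, sending coordinates within $1/4$ of $0$ or $1$ to $0$ or $1$. Then interpolate multi-affinely. After pulling back, the $F_j$ are continuous on $[0,1]^d$, logarithmic on each cell, and zero on the boundary.

For a small $F$ of this kind, let $F'$ be the logarithm of the Lagrange interpolation of $\exp F$ in $t_1$ at the nodes of the grid. Then $F-F'$ is a sum of continuous functions, each supported between two consecutive nodes. Repeat this in the other variables. We find that $F$ is a sum of functions, each supported on a box, logarithmic on it, and zero on its boundary. Every side of such a box is either $[0,1]$ or an interval of the grid.

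Expand (\ref{form}), and rescale the intersection of the supports in each term. We are reduced to integrals of (\ref{form}) over $[0,1]^d$, with $F_j$ logarithmic, such that for each $k$ some $F_j$ vanishes on both faces $t_k=0,1$. By Stokes' theorem, such an integral is alternating in all the $F_j$.

\medskip
\emph{Step 3: all functions vanish on all faces.} This step is an explicit use of the Steinberg relation. Let $S(F)$ be the set of $k$ such that $F$ vanishes on both faces $t_k=0,1$. Move two of the functions, $F$ and $G$, to the first two places, and suppose that $S(F)$ is not empty. Put $q=\prod_{k\in S(F)}t_k(1-t_k)$. After the substitution $t_k\mapsto3t_k^2-2t_k^3$, we have $\exp F=1+q^2h$ with $h$ Nash and small. For $g=\exp G$ and for $g=1$, define
\[ A_g=F+\log(1+qg),\qquad B_g=\log\bigl(1+qh(1+qg)/g\bigr). \]
Then $\exp A_g=1+qg\exp B_g$, and hence
\[ A_g\,\dd B_g=\dd\Phi_g-F\,\dd\log(qg),\qquad \Phi_g=\Li_2(-qg)-\Li_2(-qg\exp B_g). \]
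Subtracting the two cases, and now writing $g=\exp G$, we get
\[ F\,\dd G=(A_1-A_g)\,\dd B_1+A_g\,\dd(B_1-B_g)+\dd(\Phi_g-\Phi_1). \]
The function $\Phi_g-\Phi_1$ vanishes on the faces in $S(F)\cup S(G)$. On every other face, one of the remaining $F_j$ vanishes. So the last term contributes nothing.

In each of the two new pairs, both functions vanish on the faces in $S(F)$, and one vanishes on those in $S(F)\cup S(G)$. Repeating the operation with that one in the role of $F$, we make both vanish on $S(F)\cup S(G)$. We do this for the pairs $(F_0,F_j)$ in turn, and then once more. Now every $F_j$ vanishes on the whole boundary.

\medskip
\emph{Step 4: torus coordinates.} Put $t_k=(2-x_k-x_k^{-1})/4$. The $F_j$ become logarithmic on $\T^d$ and vanish where some $x_k=\pm1$. The cube becomes the product $\Sigma$ of the upper half circles. For large $N$ write
\[ \dd F_k=N\bigl(\dd\log(x_k\exp(F_k/N))-\dd\log x_k\bigr). \]
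Expanding gives integrals of $F_0\bigwedge\dd\log x_k'$, where each $x_k'$ is $x_k$ or $x_k\exp(F_k/N)$. The map $x\mapsto x'$ is close to the identity near $\T^d$ and fixes the hypersurfaces $x_k=\pm1$ pointwise. So it has a Nash inverse, and the image of $\Sigma$ is homotopic to $\Sigma$ relative to its boundary.

Let $w$ be $\exp F_0$ written in the coordinates $x'$. The normalized real part of the integral is $\int_\Sigma\log|w|$, and $w=1$ where some $x_k'=\pm1$. Finally, write the indicator function of each half circle, except the first, as $(1+\sgn\im b_j)/2$. This gives a rational combination of numbers $J(w)$.

\medskip
For the second assertion, write $\nu$ in terms of Nash cubes $f$ by Step 1. Apply Steps 2--4 to the cubes $(f(t_1,\dots,t_{n-1}),E(\delta t_n))$. All the choices can be made uniformly in $\delta$, and all the operations are Nash in $\delta$.
\qed

\section*{Appendix 2: Proof of Proposition \ref{model}}

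The function $\ii s^T$ is real on $2T$ rays from $s=0$ to $s=\infty$, that is, from $t=-1$ to $t=1$. We bend these rays away from $s=-1$, which is the point $t=\infty$. All constants in this appendix are absolute.

\medskip
\emph{The function $z$.} Write $\log s=\rho+\ii\theta$ with $|\theta|\le\pi$. Let $\theta_j=\pi(j+\frac12)/T$ for $-T\le j<T$. Fix a smooth function $q(\rho)$ with values in $[\frac12,1]$, equal to $\frac12$ for $|\rho|\le1$ and to $1$ for $|\rho|\ge2$. Put $d_j=\theta-q(\rho)\theta_j$. Let $\eta$ be a small constant and $h=\eta/T$. For $1\le l\le5$ let
\[ A_l=\{|\rho|\ge3-lh\}\cup\bigcup_j\{|d_j|\le lh\}, \]
including the points $s=0,\infty$. These sets lie in a fixed disc of the $t$-plane. The distance from $A_l$ to the complement of $A_{l+1}$ is at least $h/C$.

Define
\[ H_j=T(\rho+\ii\theta_j)+\frac{\ii Td_j}{1+\ii q'(\rho)\theta_j}. \]
Differentiating gives $(\partial_\rho+\ii\partial_\theta)H_j=O(T|d_j|)$. Also $H_j=T\log s$ for $|\rho|\ge2$. Let $\chi$ be a bump function equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. Put
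\[ G_0=\exp\sum_j\chi(Td_j)(H_j-T\log s). \]
The supports of the summands are disjoint. The modulus of $G_0$ lies between two positive constants, and $G_0=1$ for $|\rho|\ge2$. Its first two derivatives are bounded by a power of $2T$. On $A_5$ we have $\bar\partial G_0=O(\eta)$.

For $|d_j|\le4h$, the argument of $\ii s^TG_0$ is $Td_j/(1+q'^2\theta_j^2)$ modulo $\pi$. For $|\rho|\ge2$ it is $T(\theta-\theta_j)$ modulo $\pi$. So on $A_4\setminus A_1$ it stays at distance at least $\eta/C$ from $\pi\Z$.

By the Cauchy--Pompeiu formula,
\[ G_0(s)=1+\frac1\pi\int\frac{\bar\partial G_0(\zeta)}{s-\zeta}\,\dd\mathrm{Area}(\zeta). \]
The part of $A_5$ with $|\rho|\le2$ has area $O(\eta)$, so it contributes $O(\eta^{3/2})$. Discard it. Replace the rest by a Riemann sum whose mesh is a large negative power of $2T$, and round its data to Gaussian rationals with a common denominator of polynomial size. We obtain $G\in\Q(\ii)(s)$, of size at most $CT^C$, with $G-G_0=O(\eta^{3/2})$ on $A_4$. Its poles lie in a fixed disc of the $t$-plane. Set
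\[ z=\ii\,\frac{s^TG+((1-t^2)/R_1)^T}{1+((1-t^2)/R_1)^T}, \]
with $R_1$ a large integer. On $A_4$ we have $z=\ii s^TG_0\,(1+O(\eta^{3/2}))$. For large $|t|$ we have $|s^TG|\le C^T$. Fixing $\eta$ small and then $R_1$ and $R$ large, we get $A_4\subset\{|t|<R\}$ and
\begin{equation}\label{zprop}
\begin{gathered}
C^{-1}\le|z/s^T|\le C\ \text{ on }A_4,\qquad |\im z|\ge|z|/C\ \text{ on }A_4\setminus A_1,\\
|z-\ii|\le\tfrac1{10}\ \text{ for }|t|\ge R.
\end{gathered}
\end{equation}

\medskip
\emph{The function $c$.} Let $\kappa$ be small in terms of the constant in (\ref{zprop}). Apply the same approximation to a smooth function equal to $1$ on $A_2$ and to $0$ outside $A_3$. Add one small partial fraction, with its pole in $A_3\setminus A_2$, so that the result $c_0$ equals $1$ at $s=0$ as well as at $s=\infty$. By Schwarz's lemma we may arrange that $|c_0-1|\le\kappa\Delta/8$ on $A_1$, and that $|c_0|\le\kappa/8$ outside $A_4$. Put $c=(1+9F_{T,T}(c_0))/10$. Its size is at most $CT^C$. By (\ref{Fbound}),
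\[ |c-1|\le\kappa\Delta^T\ \text{ on }A_1,\qquad |c-\tfrac1{10}|\le\tfrac1{20}\ \text{ outside }A_4. \]

\medskip
\emph{Verification.} We have $\bigl|\log|E(pz)|\bigr|\ge2|p|\,|\im z|/(1+|z|^2)$. So at a point where $|x|=1$,
\[ \frac{2|\im z|}{1+|z|^2}\le\kappa\Delta^T. \]
Together with (\ref{zprop}), this proves (i). It also shows that $z$ is close to the real projective line at such a point, so that $\frac12\le|Y(z)|\le2$. The same bounds hold for $|z-\ii|\le\frac1{10}$.

On $A_4$, the quantity $\Delta^T$ is comparable with $|z|/(1+|z|^2)$. There $|x|=1$ forces $|\im z|\le C\kappa|z|$. Hence the curve $|x|=1$ avoids $A_4\setminus A_1$, and (ii) follows.

On the part of this curve outside $A_4$ we have $|y|<1$. On the part in $A_1$, the number $\log|Y(z)|$ has the sign of $\re z$ and modulus at least $\Delta^T/C$. It dominates $\log|c|+\re g$. So $|x|=|y|=1$ only at $t=\pm1$, and the boundary of the chain in (iii) is supported at these two points.

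Near $t=-1$ we have $\log x=2\ii pz\,(1+O(\kappa))$, and $z$ has a zero of order $T$. The curve therefore has $2T$ branches there, and $|y|>1$ on the $T$ of them where $k\re z>0$. Along these, $\arg x$ increases away from $-1$ if $kp>0$, and decreases if $kp<0$. Thus $[-1]$ has coefficient $-kT\sgn p$ in the boundary. A boundary has degree zero, which gives (iii).
\qed

\end{document}
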